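\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\bc}{\mathbb{C}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\bh}{\mathbb{H}}
\newcommand{\bd}{\mathbb{D}}
\newcommand{\cf}{\mathcal{F}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\ca}{\mathcal{R}}
\newcommand{\chz}{c^{\circ}_{HZ}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}

\title[The Hofer--Zehnder Capacity of Cotangent Bundles]{The Hofer--Zehnder Capacity of Cotangent Bundles of Non-Aspherical Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $\pi_1$-sensitive Hofer--Zehnder capacity of the disc cotangent bundle of a closed manifold $M$ is finite whenever $M$ is not aspherical. Hence almost every level of a proper Hamiltonian on $T^*M$ carries a contractible periodic orbit, and the Weinstein conjecture holds for all closed hypersurfaces of contact type in $T^*M$. Magnetic terms are allowed. The proof uses the loop homology spectral sequence of Cohen, Jones and Yan with coefficients in a derived local system, which we build from the Pontryagin ring of the double loop space of $M$.
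\end{abstract}
\maketitle

\section*{Introduction}

A compactly supported smooth function $H\le 0$ on a symplectic manifold $W$ is \emph{admissible} if its Hamiltonian flow has no nonconstant contractible closed orbit of period at most $1$. The $\pi_1$-sensitive Hofer--Zehnder capacity of $W$ is
$$\chz(W)=\sup\{-\min H \,:\, H \text{ admissible}\}.$$
It is an upper bound for the ordinary Hofer--Zehnder capacity, and so for the Gromov width. When it is finite, almost every hypersurface in a thickening $\{\Sigma_t\}$ of a closed hypersurface of $W$ carries a contractible closed characteristic \cite{HZ,MS}.

Let $M$ be a closed Riemannian manifold and let $D_R^*M\subset T^*M$ be the open disc bundle of radius $R$. It is a long-standing problem to decide when $D_R^*M$ has finite capacity. If $M$ has no contractible closed geodesic, for instance if its curvature is nonpositive, then functions of $|p|$ show that $\chz(D_R^*M)=\infty$. Such manifolds are \emph{aspherical}: $\pi_j(M)=0$ for all $j\ge2$. Every other closed manifold has a contractible closed geodesic, by the argument of Lyusternik and Fet. The question is whether every such manifold has finite capacity.

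Hofer and Viterbo \cite{HV} found closed characteristics on contact type hypersurfaces that enclose the zero section, and Viterbo \cite{V2} treated arbitrary contact type hypersurfaces when $M$ is simply connected. Irie \cite{I} used the loop product to bound the ordinary capacity when $M$ has a circle action with noncontractible orbits. Finiteness of $\chz(D_R^*M)$ was proved by Albers, Frauenfelder and Oancea \cite{AFO} when the Hurewicz map $\pi_2(M)\to H_2(M)$ is nonzero, and by Frauenfelder and Pajitnov \cite{FP} when $M$ is rationally inessential. The work closest to ours is that of Barraud, Damian, Humili\`ere and Oancea \cite{BDHO}. They introduced differential graded local coefficients into this problem and singled out the dichotomy between aspherical and non-aspherical manifolds. They obtained contractible orbits over non-aspherical manifolds under further hypotheses on the manifold or on the hypersurface.

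We answer the question with no further hypothesis. For a closed $2$-form $\sigma$ on $M$, write $\omega_\sigma=d(p\,dq)+\pi^*\sigma$, where $\pi:T^*M\to M$ is the projection. The form $\sigma$ is \emph{weakly exact} if it integrates to zero over every $2$-sphere. The standard symplectic form is $\omega_0$.

\begin{theorem}\label{main}
Let $M$ be a closed, connected Riemannian manifold which is not aspherical, and let $R>0$.
\begin{enumerate}
\item For every weakly exact closed $2$-form $\sigma$, $\chz(D_R^*M,\omega_\sigma)<\infty$.
\item For the standard forms, $\chz(D_R^*M\times\bc^n)$ is bounded independently of $n$.
\end{enumerate}
\end{theorem}

For example, the theorem applies to the connected sum of any two oriented aspherical manifolds of dimension at least $4$. These are rationally essential and have $\pi_2=0$. If $\sigma$ is not weakly exact, then $\chz(D_R^*M,\omega_\sigma)$ is finite by a theorem of Groman and Merry \cite{GM}. The two results together give the following. For Tonelli Hamiltonians, compare Asselle and Benedetti \cite{AB}.

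\begin{theorem}\label{orbits}
Let $M$ be closed, connected and not aspherical, and let $\sigma$ be any closed $2$-form on $M$.
\begin{enumerate}
\item If $E$ is a proper smooth function on $(T^*M,\omega_\sigma)$, then almost every nonempty level of $E$ carries a nonconstant periodic orbit which is contractible in $T^*M$.
\item Every closed hypersurface of contact type in $(T^*M,\omega_\sigma)$, and more generally every closed stable hypersurface, carries a closed characteristic (possibly multiply covered) which is contractible in $T^*M$.
\end{enumerate}
\end{theorem}

Both theorems rest on a vanishing theorem in loop homology. Let $M$ be oriented of dimension $d$, and let $L_0M$ be the space of contractible free loops, with $M\subset L_0M$ the constant loops. By a local system we mean a local system of chain complexes over a field $k$, as recalled in section 1. A local system $\cf$ on $L_0M$ is \emph{unital} if it comes with a map $s:k_M\to\cf|_M$ from the constant system which is nonzero on the homology of the fibers. Put
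$$\bh_*(L_0M;\cf)=H_{*+d}(L_0M;\cf).$$

\begin{theorem}\label{vanish}
A closed, connected, oriented manifold $M$ is not aspherical if and only if, over some field, there is a unital local system $\cf$ on $L_0M$ with $\bh_j(L_0M;\cf)=0$ for all $j\ge0$.
\end{theorem}

Our method comes from Cohen, Jones and Yan \cite{CJY}. They compute intersections in the loop space by collapsing onto a neighborhood of a diagonal and capping with its Thom class. They then read off loop homology from a second quadrant spectral sequence, whose input is the cohomology of $M$ and a Pontryagin ring. We use both steps with local coefficients, and the relevant Pontryagin ring is that of $\Omega^2M$.

The principle that one bounds the capacity by killing the class $s_*[M]$ in the loop space is due to \cite{AFO} for ordinary local systems and to \cite{BDHO} for differential graded ones. They work with Floer homology. We prove the version we need directly, including the magnetic term. The proof combines a broken geodesic approximation in the manner of Chaperon and Viterbo \cite{C,V1} with a linking argument in the manner of \cite{HZ}. The main new point is theorem \ref{vanish}. We prove nothing new about aspherical manifolds; to our knowledge the finiteness of the ordinary capacity remains open for them in general.

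The paper has three sections. Section 1 constructs an intersection map on spaces of geodesic polygons. Section 2 sets up the spectral sequence and proves theorem \ref{vanish}. Section 3 derives an explicit bound for the capacity, and from it theorems \ref{main} and \ref{orbits}.

\section{The Intersection Map}

Unless stated otherwise, $M$ is a closed, connected, oriented Riemannian manifold of dimension $d$. In this section we show that certain discs of polygons prevent the class $s_*[M]$ from vanishing.

A \emph{local system} on a space $Y$ is a functor $\cf$ from the singular complex of $Y$ to the derived $\infty$-category of $k$. Its fibers $\cf_y$ may be unbounded and of infinite type. The homology $H_*(Y;\cf)$ is that of its homotopy colimit. We use the following standard facts; see \cite{ABG,L}.

\begin{enumerate}
\item[(L1)] Homology with local coefficients is defined for pairs, satisfies excision, and has compact supports. It admits cross and cap products with ordinary classes, naturally in $\cf$. A homotopy between maps $f$ and $g$ gives an equivalence $f^*\cf\simeq g^*\cf$.
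\item[(L2)] For $f:Y\to Y'$, the functor $f^*$ has a left adjoint $f_!$ and a right adjoint $f_*$. Both commute with homotopy base change, and $H_*(Y';f_!\cf)=H_*(Y;\cf)$.
\item[(L3)] Let $Y$ be connected, let $j:\{y\}\to Y$ be a base point, and put $\ca=C_*(\Omega Y;k)$. Local systems on $Y$ are equivalent to differential graded $\ca$-modules, with $j_!k=\ca$ and $j_*k=\Hom_k(\ca,k)$. There is a strongly convergent Eilenberg--Moore spectral sequence
$$\Tor^{H_*(\Omega Y)}(k,H_*(\cf_y))\Longrightarrow H_*(Y;\cf).$$
\end{enumerate}

Our loops are continuous maps $\br/\bz\to M$. Let $L_0^\lambda M\subset L_0M$ be the compact subspace of $\lambda$-Lipschitz loops.

\begin{definition}
Let $\ell(M)\in[0,\infty]$ be the infimum of the numbers $\lambda$ for which there is a unital local system $(\cf,s)$ on $L_0M$, over some field, with $s_*[M]=0$ in $H_d(L_0^\lambda M;\cf)$.
\end{definition}

Fix $\delta>0$ smaller than the injectivity radius. For $\dist(q,q')\le\delta$ put
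$$v(q,q')=\exp_q^{-1}(q')\in T_qM.$$
Let $N\ge3$. A sequence $q=(q_j)_{j\in\bz/N}$ with $\dist(q_j,q_{j+1})<\delta$ determines a geodesic polygon, whose sides we traverse in time $1/N$ each. Let $X_N\subset M^N$ be the open set of sequences whose polygon is contractible. It is an oriented manifold of dimension $Nd$, and it contains $M$ as the constant sequences. We pull local systems back along the polygon map $X_N\to L_0M$ without changing notation. Write $v_j=v(q_j,q_{j+1})$, and for $2\lambda<N\delta$ define the compact set
$$X_N^\lambda=\{q\in X_N \,:\, |v_j|\le\lambda/N \text{ for all } j\}.$$

Suppose that $M\subset Y\subset L_0M$ and that each loop in $Y$ moves less than $\delta/2$ in any time at most $1/N$. Then sampling at the times $j/N$ defines a map $Y\to X_N$. Short geodesics give a homotopy, fixed on $M$, from the composite $Y\to X_N\to L_0M$ to the inclusion. This applies to any compact $Y$ once $N$ is large, and the composite takes values in $L_0^{N\delta}M$. Since homology has compact supports, we obtain
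\begin{equation}\label{finite}
s_*[M]=0 \text{ in } H_d(L_0M;\cf)\quad\Longrightarrow\quad \ell(M)<\infty.
\end{equation}
Taking $Y=L_0^\lambda M$ with $2\lambda<N\delta$, we obtain
\begin{equation}\label{sample}
s_*[M]=0 \text{ in } H_d(L_0^\lambda M;\cf)\quad\Longrightarrow\quad s_*[M]=0 \text{ in } H_d(X_N^\lambda;\cf).
\end{equation}

\begin{definition}
Let $2\lambda<N\delta$, and let $\bd$ be the closed disc of dimension $(N-1)d$. A \emph{$\lambda$-spanning disc} is a continuous map $u:\bd\to X_N$ such that $u(\partial\bd)$ is disjoint from $X_N^\lambda$, $u^{-1}(M)=\{0\}$, and $u$ is smooth near $0$ and transverse to $M$ there.
\end{definition}

\begin{proposition}\label{disc}
If there is a $\lambda$-spanning disc, then $\lambda\le\ell(M)$.
\end{proposition}

\begin{proof}
Let $u$ be the disc, let $x=u(0)$, and let $(\cf,s)$ be unital. Choose an open tubular neighborhood $\nu$ of the diagonal $\Delta\subset X_N\times X_N$, with Thom class $t\in H^{Nd}(\nu,\nu\setminus\Delta;k)$. For $Y=M$ or $Y=X_N^\lambda$, let $J\subset Z\subset\bd\times Y$ be the preimages of $\Delta\subset\nu$ under $(w,y)\mapsto(u(w),y)$. The set $Z$ is open. The set $J$ is closed and misses $\partial\bd\times Y$. With coefficients pulled back from $Y$, we have maps
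\begin{align*}
[\bd]\times{}:\quad & H_d(Y;\cf)\to H_{Nd}(\bd\times Y,\partial\bd\times Y;\cf),\\
\tau_*:\quad & H_{Nd}(\bd\times Y,\partial\bd\times Y;\cf)\to H_{Nd}(Z,Z\setminus J;\cf),\\
\cap\, t:\quad & H_{Nd}(Z,Z\setminus J;\cf)\to H_0(Z;\cf).
\end{align*}
Here $\tau_*$ is the Pontryagin--Thom collapse: pass to homology relative to the complement of $J$, and excise. This is the construction of \cite[\S1]{CJY}, with $X_N$ in place of $M$.

The two projections $\nu\to X_N$ are homotopic relative to $\Delta$. Over $Z$, our coefficients are therefore identified with the pullback of $u^*\cf$ from $\bd$. Since $\bd$ is contractible, the projection $Z\to\bd$ gives a fourth map
$$H_0(Z;\cf)\to H_0(\bd;u^*\cf)\cong H_0(\cf_x).$$
Let $u^!:H_d(Y;\cf)\to H_0(\cf_x)$ be the composite of all four. It is compatible with the inclusion $M\subset X_N^\lambda$.

Take $Y=M$. The first three maps commute with the change of coefficients $s$. The set $J$ is the single transverse point $(0,x)$, so with constant coefficients these maps send $[M]$ to the class of that point, up to sign. The homotopy used in the fourth map is constant at $(0,x)$. Hence
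$$u^!(s_*[M])=\pm s_x(1)\ne0.$$
So $s_*[M]\neq0$ in $H_d(X_N^\lambda;\cf)$. By (\ref{sample}) it is nonzero in $H_d(L_0^\lambda M;\cf)$, and thus in $H_d(L_0^{\lambda'}M;\cf)$ for all $\lambda'\le\lambda$.
\end{proof}

\section{The Loop Homology Spectral Sequence with Local Coefficients}

Here we prove theorem \ref{vanish}. The spectral sequence reduces it to a statement about one fiber of the evaluation map, and (L3) turns that into a statement about a commutative Hopf algebra. We make no finiteness assumption on the homotopy groups of $M$.

The evaluation $ev:L_0M\to M$ is a fibration with a section given by the constant loops. Its fiber is the identity component $\Omega_0M$ of the based loop space. Let $c:\cl\to L_0M$ be the covering space which corresponds to the subgroup $\pi_1(M)\subset\pi_1(L_0M)$. The constant loops lift to a section $i:M\to\cl$ of the fibration
$$\Gamma\longrightarrow\cl\xrightarrow{\ ev\ }M,$$
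whose fiber $\Gamma$ is the universal cover of $\Omega_0M$. Thus $\Omega\Gamma$ is the identity component $\Omega_0^2M$ of the double loop space.

Let $\cf$ be a local system on $\cl$. By (L2), $H_*(\cl;\cf)=H_*(M;ev_!\cf)$, and the fibers of $ev_!\cf$ have homology $H_*(\Gamma;\cf)$. Filter by the skeleta of $M$, and regrade by Poincar\'e duality as in \cite[\S2]{CJY}. The result is a spectral sequence
\begin{equation}\label{ss}
E^2_{-p,q}=H^p(M;H_q(\Gamma;\cf))\Longrightarrow\bh_{q-p}(\cl;\cf)=H_{q-p+d}(\cl;\cf),
\end{equation}
in which $\pi_1(M)$ acts on the coefficients. It converges because $0\le p\le d$.

Now put
$$\ca=C_*(\Omega\Gamma;k),\qquad P=H_*(\ca)=H_*(\Omega_0^2M;k).$$
The Pontryagin ring $P$ is a connected, graded commutative Hopf algebra.

\begin{proposition}\label{nontrivial}
If $M$ is not aspherical, then $P\ne k$ for some prime field $k$.
\end{proposition}

\begin{proof}
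Suppose not. Then the connected $H$-space $\Omega_0^2M$ is acyclic over $\bz$, and hence weakly contractible. So the universal cover of $M$ is a $K(G,2)$, with $G\neq0$. We show that a $K(G,2)$ cannot be finite dimensional.

Suppose first that there is a nonzero homomorphism $f$ from $G$ to a prime field $k$. Choose $g\in G$ with $f(g)\ne0$. The class $f\in H^2(K(G,2);k)$ pulls back to a nonzero class under the map $\bc P^\infty\to K(G,2)$ defined by $g$. So all its powers are nonzero.

If there is no such homomorphism, then $G$ is a divisible torsion group, and it has a summand $\bz/p^\infty$. The retract $K(\bz/p^\infty,2)$ has the mod $p$ cohomology of $K(\bz,3)$, which is nonzero in infinitely many degrees.
\end{proof}

Let $k$ be a prime field. We recall two results from \cite[4.4 and 7.11]{MM}. A connected Hopf algebra is free over each of its sub Hopf algebras. By Borel's theorem, a connected commutative Hopf algebra of finite type over $k$ is, as an algebra, a tensor product of polynomial and truncated polynomial algebras on one generator. (Exterior algebras count as truncated.)

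Every finite subset of $P$ lies in a finite dimensional graded subcoalgebra. So $P$ is the directed union of its finitely generated sub Hopf algebras $P'$, and Borel's theorem applies to each of them. The nilpotent elements of $P'$ form an ideal whose quotient is a polynomial ring. Therefore the set
$$S=\{z\in P \,:\, z \text{ is homogeneous and not nilpotent}\}$$
is closed under multiplication. Its elements are central, since they have even degree unless $k$ has characteristic $2$.

Write $P^\vee$ for the graded dual of $P$. It is a $P$-module concentrated in degrees $\le0$. The second part of the next proposition is a variant of the depth computations in \cite{FHT}.

\begin{proposition}\label{tor}
Suppose that $P\ne k$.
\begin{enumerate}
\item If $S$ contains an element of positive degree, then $\Tor^P(k,S^{-1}P)=0$.
\item Otherwise $\Tor_j^P(k,P^\vee)=0$ for $j>0$, and $k\otimes_PP^\vee$ is concentrated in negative degrees.
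\end{enumerate}
\end{proposition}

\begin{proof}
In the first case $S^{-1}P$ is flat over $P$, and $S^{-1}k=0$.

In the second case each $P'$ is a finite tensor product of truncated polynomial algebras. So it is finite dimensional, and $(P')^\vee$ is a free $P'$-module of rank one. Since $P$ is free over $P'$, the $P'$-module $P^\vee$ is a product of shifted copies of $P'$. The functors $\Tor^{P'}_j(k,-)$ commute with products, because $k$ has a resolution by finitely generated free $P'$-modules. Hence $\Tor_j^{P'}(k,P^\vee)=0$ for $j>0$. The bar complex for $P$ is the union of those for the $P'$, so $\Tor_j^P(k,P^\vee)=0$ for $j>0$.

The degree zero part of $P^\vee$ is spanned by the augmentation. Choose a homogeneous $z\ne0$ in $P$ of positive degree, and $\varphi\in P^\vee$ of degree $-|z|$ with $\varphi(z)=1$. Then $z\varphi$ is the augmentation up to sign. So $k\otimes_PP^\vee$ vanishes in degree zero.
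\end{proof}

We must now realize these two modules by local systems on all of $\cl$. This is possible because neither module involves a choice.

\begin{proposition}\label{realize}
If $P\neq k$, there is a local system $\cf$ on $\cl$ with a map $s:k_M\to i^*\cf$, nonzero on the homology of the fibers, such that $H_q(\Gamma;\cf)=0$ for all $q\ge0$.
\end{proposition}

\begin{proof}
Since $i$ is a section of $ev$, its homotopy pullback along $\Gamma\to\cl$ is the inclusion of the base point of $\Gamma$. By (L2) and (L3),
$$(i_!k_M)|_\Gamma=\ca,\qquad (i_*k_M)|_\Gamma=\Hom_k(\ca,k).$$

In the second case of proposition \ref{tor}, take $\cf=i_*k_M$. Let $s$ be the restriction to $M$ of the unit $k_\cl\to i_*k_M$. The fiber of $\cf$ has homology $P^\vee$, and $s$ sends $1$ to the augmentation.

In the first case, we localize $i_!k_M$ over each point of $M$. For $y\in M$ let $\Gamma_y=ev^{-1}(y)$, with base point $i(y)$. Let $S_y\subset H_*(\Omega\Gamma_y)$ be the set of homogeneous non-nilpotent elements. It is a central multiplicative set, so it satisfies the Ore condition. The local systems on $\Gamma_y$ on whose fiber homology $S_y$ acts invertibly therefore form a full reflective subcategory. On homology, the reflection is localization at $S_y$ \cite[\S7.2.3]{L}.

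A path from $y$ to $y'$ gives a pointed equivalence $\Gamma_y\to\Gamma_{y'}$. It induces an isomorphism of Pontryagin rings, which carries $S_y$ onto $S_{y'}$. So these subcategories are preserved by transport. A local system on $\cl$ is a section of the bundle of $\infty$-categories over $M$ whose fiber at $y$ is the category of local systems on $\Gamma_y$. Reflections are unique up to contractible choice, so they assemble over $M$ \cite[\S7.3.2]{L}. We obtain a map $i_!k_M\to\cf$ of local systems on $\cl$ which on fiber homology is $P\to S^{-1}P$. Let $s$ be its adjoint. It sends $1$ to $1\in S^{-1}P$, which is nonzero because $0\notin S$.

In both cases, proposition \ref{tor} and the spectral sequence in (L3) give $H_q(\Gamma;\cf)=0$ for $q\ge0$.
\end{proof}

Suppose that $M$ is not aspherical. Choose $k$ by proposition \ref{nontrivial} and $\cf$ by proposition \ref{realize}. Every nonzero term of (\ref{ss}) has $q<0$ and $p\ge0$, so $\bh_j(\cl;\cf)=0$ for $j\ge0$. The local system $c_!\cf$ on $L_0M$ has the same homology. Its fiber is the direct sum of the fibers of $\cf$ over the sheets of $c$, and the unit $\cf\to c^*c_!\cf$ includes one summand. Composing this unit with $s$ makes $c_!\cf$ unital.

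Conversely, suppose that $M$ is aspherical. Then $M\to L_0M$ is a weak equivalence. For any unital $(\cf,s)$, the class $s_*[M]$ has nonzero image in $H_d(M,M\setminus x;\cf)\cong H_0(\cf_x)$. So $\bh_0(L_0M;\cf)\ne0$, and theorem \ref{vanish} is proved.

\section{The Capacity of $D^*M$}

In this section we construct a spanning disc from an admissible Hamiltonian whose minimum is deep enough, and then deduce theorems \ref{main} and \ref{orbits}.

Let $\sigma$ be weakly exact. For a piecewise smooth contractible loop $\gamma$, let $\Phi(\gamma)$ be the integral of $\sigma$ over a disc bounded by $\gamma$. This does not depend on the disc. Put
$$\phi(\lambda)=\sup\{|\Phi(\gamma)| \,:\, \operatorname{length}(\gamma)\le\lambda\}.$$
This number is finite. Indeed, by the Arzel\`a--Ascoli theorem each such loop, parametrized with constant speed, is uniformly close to one of finitely many of them, and the two cobound an annulus of bounded area.

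\begin{theorem}\label{bound}
For all $R>0$ and $\lambda>\ell(M)$,
$$\chz(D_R^*M,\omega_\sigma)\le R\lambda+\phi(\lambda).$$
In particular, $\chz(D_R^*M,\omega_0)\le R\,\ell(M)$.
\end{theorem}

Assume, to reach a contradiction, that $H$ is admissible and that
\begin{equation}\label{deep}
m=-\min H>R\lambda+\phi(\lambda).
\end{equation}
Let $\rho$ be a smooth function with $\rho(0)=0$ and $0\le\rho'\le1$, such that the zero set of $\rho'$ in $[-m,0]$ is a short interval beginning at $-m$. Then $\rho\circ H$ is admissible, and we can choose $\rho$ so that it still satisfies (\ref{deep}). Replacing $H$ by $\rho\circ H$, we may assume that the set $\{H=-m\}$ has nonempty interior and that the Hessian of $H$ vanishes at all its points.

Identify $T^*M$ with $TM$ by the metric. For a function $K$ on $T^*M$, let $K_p$ and $K_q$ be its vertical and horizontal gradients for the Levi-Civita connection. The Hamiltonian vector field, defined by $\omega_\sigma(\cdot,X_K)=dK$, has horizontal and vertical components
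\begin{equation}\label{ham}
X_K=\bigl(K_p,\ \sigma(\cdot,K_p)-K_q\bigr).
\end{equation}

Choose $0<R_0<R_1<R$ such that $H$ is supported in $\{|p|\le R_0\}$. Choose a smooth convex function $h$ on $[0,\infty)$ with $h=0$ on $[0,R_1]$ and $h'=1$ on $[R,\infty)$. Then
\begin{equation}\label{h}
h\ge0,\qquad 0\le h'\le1,\qquad rh'(r)-h(r)\le r-h(r)\le R.
\end{equation}

Let $V_N\to X_N$ be the vector bundle with fiber $\bigoplus_jT_{q_j}M$. We write its points as $(q,p)$ and put $z_j=(q_j,p_j)$. On the open set where no $p_j$ vanishes, define
$$f_N(q,p)=N\sum_j\langle p_j,v_j\rangle\Big/\sum_j|p_j|.$$
By Sard's theorem there is a number $\mu$ with $\ell(M)<\mu<\lambda$ which is a regular value of every $f_N$. Put
$$K(q,p)=H(q,p)+\mu h(|p|).$$
Then $K\ge-m$, and both $K_p$ and $K_q$ are bounded. Write $\eps=1/N$, and consider only $N$ so large that $\eps|K_p|\le\delta/4$ everywhere. In particular $2\mu<N\delta$. The \emph{discrete action} is the smooth function
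\begin{equation}\label{action}
A_N(q,p)=\sum_j\langle p_j,v_j\rangle+\Phi(q)-\eps\sum_jK(z_j)
\end{equation}
on $V_N$, where $\Phi$ is evaluated on the polygon of $q$.

To compute its gradient, let $B(q,q'):T_{q'}M\to T_qM$ be the derivative of $v(q,q')$ in $q'$. Let $-C(q,q'):T_qM\to T_qM$ be its covariant derivative in $q$. Up to errors $O(|v|^2)$, $B$ is parallel transport and $C$ is the identity. We take $\delta$ from the outset so small that $B$, $C$ and their inverses have norm at most $2$.

The derivative of $\Phi$ along a variation field $\xi$ is $\int\sigma(\xi,\dot\gamma)\,dt$. On each side of a polygon, $\xi$ is the Jacobi field determined by its values at the two vertices. Hence
$$d\Phi(\xi)=\sum_j\bigl(\langle\alpha(q_j,q_{j+1}),\xi_j\rangle+\langle\beta(q_j,q_{j+1}),\xi_{j+1}\rangle\bigr),$$
where $\alpha$ and $\beta$ are smooth and independent of $N$. After parallel transport, each equals $\frac12\sigma(\cdot,v)+O(|v|^2)$. Let a subscript $j$ denote evaluation at $(q_j,q_{j+1})$. The vertical and horizontal gradients of $A_N$ are
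\begin{align}
\nabla_{p_j}A_N&=v_j-\eps K_p(z_j),\label{dp}\\
\nabla_{q_j}A_N&=B_{j-1}^*p_{j-1}+\beta_{j-1}-C_j^*p_j+\alpha_j-\eps K_q(z_j).\label{dq}
\end{align}
By (\ref{dq}) there is a constant $c_0>0$, independent of $N$, such that
\begin{equation}\label{compare}
|\nabla_qA_N|\le1\quad\Longrightarrow\quad |p_{j+1}|\le4|p_j|+c_0\ \text{ for all } j.
\end{equation}

\begin{proposition}\label{nocrit}
For all large $N$, the function $A_N$ has no critical value greater than $m$.
\end{proposition}

\begin{proof}
For $z=(q,p)\in T^*M$ let $q^+=\exp_q(\eps K_p(z))$, and define
\begin{align*}
G_\eps(z)&=\bigl(q^+,\ B(q,q^+)^*p+\beta(q,q^+)\bigr),\\
F_\eps(z)&=\bigl(q,\ C(q,q^+)^*p-\alpha(q,q^+)+\eps K_q(z)\bigr).
\end{align*}
These maps are smooth in $(\eps,z)$, and $F_0=G_0$ is the identity. By (\ref{dp}) and (\ref{dq}), a critical point of $A_N$ satisfies $F_\eps(z_{j+1})=G_\eps(z_j)$ for all $j$.

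For small $\eps$, the map $F_\eps$ embeds $\{|p|\le4R+c_0\}$, and the image contains $G_\eps(\{|p|\le R\})$. So $\psi_\eps=F_\eps^{-1}G_\eps$ is defined on $\{|p|\le R\}$ and is smooth in $(\eps,z)$. By (\ref{compare}), a critical point satisfies
$$z_{j+1}=\psi_\eps(z_j)\qquad\text{whenever } |p_j|\le R.$$
The map $\psi_\eps$ fixes each critical point of $K$ in its domain. The expansions of $B$, $C$, $\alpha$ and $\beta$ give, at $\eps=0$,
$$\partial_\eps G_\eps=\bigl(K_p,\tfrac12\sigma(\cdot,K_p)\bigr),\qquad \partial_\eps F_\eps=\bigl(0,K_q-\tfrac12\sigma(\cdot,K_p)\bigr).$$
Their difference is $X_K$, by (\ref{ham}). Thus $\psi_\eps$ differs from the time $\eps$ flow of $X_K$ by $O(\eps^2)$.

Consider a critical point with $|p_j|>R_0$ for all $j$. By (\ref{dp}), $v_j=\eps\mu h'(|p_j|)p_j/|p_j|$, so its polygon has length at most $\mu$. By (\ref{h}) and (\ref{deep}),
$$A_N=\eps\mu\sum_j\bigl(|p_j|h'(|p_j|)-h(|p_j|)\bigr)+\Phi(q)\le R\lambda+\phi(\lambda)<m.$$
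So a critical point with $A_N>m$ has $|p_j|\le R_0$ for some $j$. For small $\eps$, the map $\psi_\eps$ sends $\{|p|\le R_0\}$ into $\{|p|<R_1\}$, and it fixes $\{R_0<|p|<R_1\}$ pointwise. Hence all the $z_j$ lie in $\{|p|<R_1\}$, where $K=H$.

Suppose that such critical points exist for infinitely many $N$. Pass to a subsequence along which $z_0$ converges to a point $z$. By Gronwall's inequality, $z_j$ is within $O(\eps)$ of the image of $z_0$ under the time $j/N$ flow of $X_H$, uniformly for $0\le j\le N$. So the orbit of $z$ is $1$-periodic. Its projection is a uniform limit of contractible polygons, so it is contractible. Since $H$ is admissible, the orbit is constant.

Thus $dH(z)=0$ and the $z_j$ converge to $z$ uniformly in $j$. By (\ref{dp}) the lengths of the polygons tend to zero, and so the critical values tend to $-H(z)$. It follows that $H(z)=-m$. By our choice of $H$, the derivative of $X_H$ vanishes at $z$.

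In a chart about $z$, write $\psi_\eps(w)=w+\eps\eta_\eps(w)$. Here $\eta$ is smooth in $(\eps,w)$ and $\eta_0=X_H$. For small $\eps$, the map $\eta_\eps$ is $\frac12$-Lipschitz on a fixed small ball about $z$, and this ball contains all the $z_j$. Let $a=\max_j|\eta_\eps(z_j)|$. Then $|z_i-z_j|\le a$ for all $i,j$, and periodicity gives $\sum_i\eta_\eps(z_i)=0$. Therefore
$$|\eta_\eps(z_j)|=\Bigl|\eps\sum_i\bigl(\eta_\eps(z_j)-\eta_\eps(z_i)\bigr)\Bigr|\le\frac a2$$
for every $j$. So $a=0$ and all the $z_j$ coincide. Then $A_N=-H(z_0)\le m$, a contradiction.
\end{proof}

Fix such an $N$ and write $A=A_N$. Choose a smooth, compactly supported function $\chi:X_N\to[0,1]$ which equals $1$ where all $|v_j|\le\delta/2$. Consider the vector field
$$\zeta=\nabla_pA+\chi\nabla_qA$$
on $V_N$. We measure lengths in the product of the Sasaki metrics.

\begin{proposition}\label{ps}
For every $b>m$, the function $|\zeta|$ has a positive lower bound on $\{A\ge b\}$.
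\end{proposition}

\begin{proof}
Suppose that $\zeta\to0$ along a sequence in $\{A\ge b\}$. By (\ref{dp}), eventually all $|v_j|\le\delta/2$. Then $q$ stays in a compact set on which $\chi=1$, so $\nabla A\to0$. If $p$ were bounded along a subsequence, we would obtain a critical point with $A\ge b$, contrary to proposition \ref{nocrit}. Hence $r=\sum_j|p_j|\to\infty$.

Applying (\ref{compare}) around the cycle shows that each ratio $|p_j|/r$ is eventually bounded away from zero. So a subsequence of $(q,p/r)$ converges to a point $(\hat q,\hat p)$ with no $\hat p_j$ equal to zero. For $|p_j|\ge R$ we have $K_p(z_j)=\mu p_j/|p_j|$. Pass to the limit in (\ref{dp}), and in (\ref{dq}) divided by $r$. At $(\hat q,\hat p)$ we find
$$v_j=\eps\mu\,\hat p_j/|\hat p_j|,\qquad B_{j-1}^*\hat p_{j-1}=C_j^*\hat p_j.$$
These equations say that the function $\sum_j(\langle p_j,v_j\rangle-\eps\mu|p_j|)$ and its derivative vanish at $(\hat q,\hat p)$. So $\mu$ is a critical value of $f_N$, contrary to its choice.
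\end{proof}

We now construct a $\mu$-spanning disc. From (\ref{action}) and (\ref{h}) we have
\begin{equation}\label{upper}
A\le m\ \text{ over } M,\qquad\quad A\le m+R\mu+\phi(\mu)\ \text{ over } X_N^\mu.
\end{equation}

Let $(x,\bar p)$ be an interior point of $\{H=-m\}$, and choose a smooth function $g$ on $M$ with $\nabla g(x)=\bar p$. For $\kappa>0$, define a section $\theta$ of $V_N$ by
$$p_j=\nabla g(q_j)+\kappa v_j.$$
Taylor's formula gives $\langle\nabla g(q_j),v_j\rangle=g(q_{j+1})-g(q_j)+O(|v_j|^2)$, and the differences cancel in the sum over $j$. For short polygons, $\Phi(q)=O(\sum_j|v_j|^2)$, since $N$ is fixed. Neither estimate involves $\kappa$.

Choose $\kappa$ large. Then choose a closed ball $\bd_0$ in the slice $\{q_0=x\}$ of $X_N$, centered at the constant polygon at $x$, and so small that $K(z_j)=-m$ on $\theta(\bd_0)$ for all $j$. We obtain
$$A(\theta(q))\ge m+\sum_j|v_j|^2\qquad\text{for } q\in\bd_0.$$
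The ball $\bd_0$ has dimension $(N-1)d$. It meets $M$ only at its center, and does so transversely. In particular $A\ge b$ on $\theta(\partial\bd_0)$ for some $b>m$.

The vector field $\zeta/\sqrt{1+|\zeta|^2}$ has bounded length, and it is vertical outside the preimage of a compact subset of $X_N$. So it has a complete flow $\Psi_t$. Since $dA(\zeta)\ge|\zeta|^2$, proposition \ref{ps} shows that $A$ increases along this flow, on $\{A\ge b\}$, at a rate bounded below by a positive constant. Choose $T$ with
$$A>m+R\mu+\phi(\mu)\quad\text{on } \Psi_T(\theta(\partial\bd_0)).$$
Let $\bd=\bd_0\cup(\partial\bd_0\times[0,T])$. Define $u:\bd\to X_N$ to be the inclusion on $\bd_0$, and let $u(q,t)$ be the projection of $\Psi_t(\theta(q))$. By (\ref{upper}), the collar misses $M$ and $u(\partial\bd)$ misses $X_N^\mu$. So $u$ is a $\mu$-spanning disc. Proposition \ref{disc} gives $\mu\le\ell(M)$, contrary to the choice of $\mu$. This proves theorem \ref{bound}.

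\medskip
We turn to theorem \ref{main}. An admissible Hamiltonian lifts to an admissible Hamiltonian over any finite cover of $M$, so we may assume that $M$ is oriented. By theorem \ref{vanish} there is a unital local system with $H_d(L_0M;\cf)=0$. Then $\ell(M)<\infty$ by (\ref{finite}), and theorem \ref{bound} gives part (1).

For part (2), first observe that $\ell(M\times T^n)\le\ell(M)$ for every flat metric on the torus $T^n$. Indeed, pull a unital local system back from $L_0M$ to $L_0(M\times T^n)$. If $s_*[M]$ vanishes on $L_0^\lambda M$, then $s_*[M]\times[T^n]$ vanishes on $L_0^\lambda M\times T^n\subset L_0^\lambda(M\times T^n)$.

Now let $H$ be admissible on $D_R^*M\times\bc^n$. Any ball in $\bc^n$ embeds symplectically in $T^*T^n$, so we may regard $H$ as a function on $T^*(M\times T^n)$. It is still admissible, because a contractible orbit has contractible projection to $M$. If the metric on $T^n$ is scaled up enough, the support of $H$ lies in $D_R^*(M\times T^n)$. Theorem \ref{bound} then gives
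$$\chz(D_R^*M\times\bc^n)\le R\,\ell(M),$$
which proves theorem \ref{main}.

\medskip
Finally we prove theorem \ref{orbits}. The capacity $\chz(D_R^*M,\omega_\sigma)$ is finite for every $R$. This is theorem \ref{main} if $\sigma$ is weakly exact. Otherwise it is the theorem of \cite{GM} quoted in the introduction, applied if necessary to the orientation cover. Every compact subset of $T^*M$ lies in some $D_R^*M$. So by the almost existence theorem \cite{MS}, almost every member of a thickening of a closed hypersurface carries a contractible closed characteristic.

The regular values of a proper function $E$ form an open set of full measure, and the levels near a nonempty regular level form a thickening of it. This gives part (1). A stable hypersurface has a thickening in which all the characteristic foliations are identified by an isotopy, and hypersurfaces of contact type are stable \cite{HZ}. This gives part (2), and theorem \ref{orbits} is proved.

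\end{document}
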